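# The cohomological equation for horocycle flows in variable curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the cohomological equation for the horocycle flow of any three-dimensional contact Anosov flow with orientable unstable bundle, with no pinching assumption. A function of class $C^{1+\varepsilon}$ is a Hölder coboundary if and only if it is annihilated by the Ruelle resonant states on one-forms with $\operatorname{Re}\lambda\ge0$. These states form an infinite family and span a dense subspace of the invariant distributions of order $1+$. We also expand ergodic integrals over all these resonances, with a polylogarithmic remainder.

## 1. Introduction

Let $M$ be a closed connected 3-manifold with a smooth contact form $\alpha$ whose Reeb field $X$ generates an Anosov flow $\varphi_t$. Assume that the unstable bundle $E_u$ is orientable. The main example is the geodesic flow of a closed oriented surface of negative curvature. Let $m$ be the normalized contact volume, let $h_{\rm top}$ be the topological entropy, and put
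$$\mu_{\min}=\lim_{t\to\infty}t^{-1}\inf_x\log\|d\varphi_t|_{E_u(x)}\|.$$

Fix $0<\varepsilon\le\frac14$ and a nowhere vanishing $C^{1+\varepsilon}$ section $V$ of $E_u$. Its flow is a *horocycle flow*. For an orbit arc $\gamma$, write $|\gamma|$ for its duration and $\int_\gamma f$ for the ergodic integral. We study the growth of $\int_\gamma f$ and the *cohomological equation* $Vu=f$.

### Previous results

In constant curvature, Flaminio and Forni [FF] used representation theory to classify the invariant distributions, to show that they are the only obstructions to solving $Vu=f$, and to expand ergodic integrals. Bufetov and Forni [BF] expressed this expansion through finitely additive measures on arcs.

Giulietti and Liverani [GL] related such obstructions to Ruelle resonances in a model on the torus. They conjectured an analogous theory, with countably many obstructions, in variable curvature. The results in that direction are the following.

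* Faure and Guillarmou [FG, §3] proved that the resonant states with $\operatorname{Re}\lambda>h_{\rm top}-\mu_{\min}$ are invariant distributions. This gives necessary conditions for solvability.
* Adam and Baladi [AB] obtained an expansion of $\int_\gamma f$ over finitely many resonances, with a power remainder, under a bunching condition.
* Castorrini and Ravotti [CR] obtained a power rate of equidistribution on surfaces without pinching.

To my knowledge, no complete set of obstructions was known in variable curvature, nor was it known whether continuous solutions are Hölder or satisfy any estimate.

### Results

On smooth one-forms $\omega$ with $\omega(X)=0$, the resolvent
$$\mathbf R(\lambda)\omega=\int_0^\infty e^{-\lambda t}\varphi_t^*\omega\,dt$$
extends meromorphically to $\mathbb C$, with values in currents and residues of finite rank [GLP, DZ1]. Let $\mathcal R$ be the set of its poles with $\operatorname{Re}\lambda\ge0$. For $\lambda\in\mathcal R$, let $\mathcal C_\lambda$ be the space of linear functionals of $\omega$ that factor through the residue at $\lambda$. These are the generalized co-resonant states.

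By [DZ1, DZ2] and mixing, the nonzero points of $\mathcal R$ are the zeros in $\{\operatorname{Re}\lambda\ge0\}\setminus\{0\}$ of the Ruelle zeta function
$$\zeta(\lambda)=\prod_{\mathfrak p\text{ primitive closed orbit}}(1-e^{-\lambda T_{\mathfrak p}}),$$
and $\dim\mathcal C_\lambda$ is the order of the zero. At the origin, $\dim\mathcal C_0=b_1(M)$.

Put $C^{1+}=\bigcup_{\varepsilon'>0}C^{1+\varepsilon'}$. A functional on $C^{1+}$ is called continuous if it is continuous on each $C^{1+\varepsilon'}$. An *invariant distribution* is a continuous linear functional $D$ on $C^{1+}(M)$ such that $D(Vw)=0$ whenever $w,Vw\in C^{1+}$. Let $\omega_f$ be the one-form that vanishes on $\mathbb RX\oplus E_s$ and satisfies $\omega_f(V)=f$.

**Theorem A (cohomological equation).** *For $\lambda\in\mathcal R$, each $C\in\mathcal C_\lambda$ extends continuously to $C^{1+}$ forms. The functionals $f\mapsto C(\omega_f)$ form a space $\mathcal I_\lambda$ of invariant distributions, and $\dim\mathcal I_\lambda=\dim\mathcal C_\lambda$.*

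*There are $\varepsilon_1,C_1>0$ such that, for $f\in C^{1+\varepsilon}(M)$, the following are equivalent.*

1. *$D(f)=0$ for all $\lambda\in\mathcal R$ and $D\in\mathcal I_\lambda$.*
2. *$D(f)=0$ for every invariant distribution $D$.*
3. *There is $u\in L^1(m)$ with $Vu=f$ weakly along almost every orbit.*
4. *There is a solution of $Vu=f$ with $\|u\|_{C^{\varepsilon_1}}\le C_1\|f\|_{C^{1+\varepsilon}}$.*

*In particular, the span of the $\mathcal I_\lambda$ is weak-∗ dense in the space of invariant distributions.*

A *cocycle* is a function $\beta(\gamma)$ of orbit arcs that is additive under concatenation and continuous in the initial point and the duration. The flow acts on cocycles by $\beta\mapsto\beta(\varphi_t\,\cdot)$.

**Theorem B (explicit formula).** *For each $\lambda\in\mathcal R$ with $\operatorname{Re}\lambda>0$ there is a finite-dimensional flow-invariant space of cocycles, on which the generator $A_\lambda$ of the flow has $A_\lambda-\lambda$ nilpotent. Its elements are $O(|\gamma|^{\operatorname{Re}\lambda/h_{\rm top}}\log^{k_\lambda-1}|\gamma|)$ as $|\gamma|\to\infty$, where $k_\lambda$ is the order of the pole.*

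*Given bases $(D_{\lambda,j})_j$ of $\mathcal I_\lambda$, there are cocycles $\beta_{\lambda,j}$ in these spaces and numbers $\tau_n\to\infty$ such that the following holds for all $f\in C^{1+\varepsilon}(M)$.*

**(a)** *The limit*
$$\beta_f=\lim_{\theta\downarrow0}\ \lim_{n\to\infty}\sum_{\substack{\operatorname{Re}\lambda>0\\|\operatorname{Im}\lambda|<\tau_n}}\ \sum_jD_{\lambda,j}(f)\,e^{\theta A_\lambda^2}\beta_{\lambda,j}$$
*exists, uniformly on arcs of bounded duration. If $k$ is the largest order of a pole on $i\mathbb R$, with $k=0$ if there is none, then for every arc*
$$\Big|\int_\gamma f-\beta_f(\gamma)\Big|\le C\|f\|_{C^{1+\varepsilon}}\log^k(2+|\gamma|).$$

**(b)** *If $f$ is annihilated by the finitely many $\mathcal I_\lambda$ with $\operatorname{Re}\lambda=0$, there is a continuous $u$ such that $\int_\gamma f=\beta_f(\gamma)+u(y)-u(x)$ for every arc from $x$ to $y$.*

**(c)** *If $\operatorname{Re}\lambda>0$ and $\mathcal I_\lambda$ does not annihilate $f$, then*
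$$\limsup_{T\to\infty}\ T^{-\operatorname{Re}\lambda/h_{\rm top}}\sup_{|\gamma|\le T}\Big|\int_\gamma f\Big|>0.$$

**Theorem C.** *The set $\mathcal R$ is infinite. For each $\eta<\mu_{\min}/2$, only finitely many of its points have $\operatorname{Re}\lambda\le\eta$.*

**Corollary D.** *The error term $\sum_{jT_{\mathfrak p}\le T}T_{\mathfrak p}-e^{h_{\rm top}T}/h_{\rm top}$ in the prime orbit theorem is not $O(e^{\eta T})$ for any $\eta<\mu_{\min}/2$. Here the sum runs over primitive orbits $\mathfrak p$ and integers $j\ge1$.*

Theorems A and B give the theory of coboundaries and ergodic integrals proposed in [GL]. We do not determine the optimal exponent $\varepsilon_1$ or treat Lipschitz solutions. We also do not claim that the series in Theorem B converges without its Gaussian factor.

Theorem C is what the band picture of Faure and Tsujii predicts. Their band theorem and Weyl law [FT2] are stated for smooth weights, and [FT1] treats one half of the unstable expansion rate. The weight relevant here is the full expansion rate, which is not smooth.

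### Method

As in [FG], we differentiate along an invariant foliation to shift the weight of the transfer operator. Here the stable derivative of $\varphi_t^*\omega_f$ is an unweighted translate of a function of mean zero, so it decays by exponential mixing (§3). This gives a resolvent that extends across $i\mathbb R$ (§4).

The main step (§5) is a high-frequency bound near $i\mathbb R$, to the left of all but finitely many points of $\mathcal R$. Stable holonomy acts on unstable test functions by modulation, and the bound then follows from the Hausdorff–Young inequality. This is a real-variable counterpart of the semiclassical arguments in [Dy, CG].

The norms are in the spirit of [Liv], the smooth decomposition of arcs is in the spirit of [GL], and the summation method goes back to Lidskii [Lid].

## 2. Preliminaries

We write $\|\cdot\|_a$ for the $C^a$ norm. Besides the facts on $\mathbf R$ and $\zeta$ above, we use three known results.

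* **(F1)** The bundles $E_u$ and $E_s$ are $C^{a}$ for every $a<2$ [HK].
* **(F2)** The flow is exponentially mixing with respect to $m$ for Hölder observables of any exponent [Do, Liv].
* **(F3)** Strong unstable and strong stable leaves carry measures that $\varphi_t$ scales by $e^{h_{\rm top}t}$ and $e^{-h_{\rm top}t}$ respectively. Arcs of length one have mass bounded above and below. The associated measure on weak stable leaves, locally the product of the strong stable measure and a smooth density along the flow, is invariant under strong unstable holonomy [Mar, BM].

### An adapted frame

Fix $0<\mu<\mu_{\min}$. There is a $C^{7/4}$ section $U$ of $E_u$, oriented like $V$, such that
$$d\varphi_tU=J_t\,U\circ\varphi_t,\qquad J_t=\exp\int_0^tr\circ\varphi_s\,ds,\qquad r\in C^{7/4},\quad \mu\le r\le\bar r:=\max r.$$
Indeed, start with any $C^{7/4}$ section, with expansion $J^0_t$, and multiply it by $\exp(-T^{-1}\int_0^T\log J^0_t\,dt)$. This gives $r=T^{-1}\log J^0_T$, which is at least $\mu$ for large $T$.

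Write $V=vU$. Replacing $(V,f)$ by $(U,f/v)$ preserves $\omega_f$, the ergodic integrals and the equation, and changes durations by a bounded factor. **From now on $V=U$.**

Let $S$ be the section of $E_s$ with $d\alpha(S,U)=1$. Then $d\varphi_tS=J_t^{-1}S\circ\varphi_t$. Let $h_s$ and $k_\rho$ be the flows of $U$ and $S$. We have
$$\varphi_th_sx=h_{\kappa_{t,x}(s)}\varphi_tx,\qquad \kappa_{t,x}(s)=\int_0^sJ_t(h_{s'}x)\,ds'.$$
The transfer operator is
$$L_tf=J_t\cdot f\circ\varphi_t=e^{t(X+r)}f.$$
It satisfies $\varphi_t^*\omega_f=\omega_{L_tf}$ and $\int_\gamma L_tf=\int_{\varphi_t\gamma}f$. For $t\ge0$, the function $U\log J_{-t}=-\int_0^tL_{-s}(Ur)\,ds$ is uniformly bounded. Hence
$$0<\kappa_{-t,x}'\le e^{-\mu t},\qquad|\kappa_{-t,x}''|\le C\kappa_{-t,x}'.\tag{2.1}$$

### Leafwise distributions

Let $\mathcal T^a_R$ be the space of $C^a$ functions on $\mathbb R$ supported in $[-R,R]$. For $F\in C^0(M)$ put
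$$\langle F,\psi\rangle_x=\int\psi(s)F(h_sx)\,ds,\qquad \|F\|=\sup_x\ \sup\big\{|\langle F,\psi\rangle_x|:\psi\in\mathcal T^{5/4}_1,\ \|\psi\|_{5/4}\le1\big\}.$$
Let $\mathfrak B$ be the completion of $C^0(M)$ in this norm.

Fix a smooth $\chi_0\ge0$ supported in $[-1,1]$ with $\sum_{j\in\mathbb Z}\chi_0(\cdot-j)=1$, so that $\int\chi_0=1$. This partition of unity shows that replacing $\mathcal T_1$ by $\mathcal T_R$ gives an equivalent norm. The identities
$$\langle F,\psi\rangle_{h_ax}=\langle F,\psi(\cdot-a)\rangle_x,\qquad\langle L_tF,\psi\rangle_x=\langle F,\psi\circ\kappa_{t,x}^{-1}\rangle_{\varphi_tx}\tag{2.2}$$
show that $L_t$ extends to a locally bounded group on $\mathfrak B$.

By density, for $F\in\mathfrak B$ the pairing is continuous in $x$. It also passes to the limit along sequences of test functions that are bounded in $\mathcal T_R^{5/4}$ and converge uniformly.

**Lemma 1.** *There is $\delta_0=\delta_0(\varepsilon)\in(0,\min(1,\varepsilon\mu/2))$ such that, if $\int g\,dm=0$, $\psi\in\mathcal T_R^\varepsilon$ and $t\ge0$, then*
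$$|\langle g\circ\varphi_t,\psi\rangle_x|\le C_Re^{-2\delta_0t}\|g\|_\varepsilon\|\psi\|_\varepsilon.$$

*Proof.* We may assume that $\psi$ has small support. In the chart $(s,v,b)\mapsto\varphi_bk_vh_sx$, the volume has a positive $C^{3/4}$ density $\mathcal J$. Apply (F2) to $g$ and
$$\psi(s)\,w^{-2}\chi_0(v/w)\chi_0(b/w)/\mathcal J.$$
This function has $C^\varepsilon$ norm $O(w^{-3}\|\psi\|_\varepsilon)$. Weak stable distances stay bounded under the forward flow, so the correlation differs from $\langle g\circ\varphi_t,\psi\rangle_x$ by $O(w^\varepsilon\|g\|_\varepsilon\|\psi\|_0)$. Take $w=e^{-ct}$ with $c>0$ small. ∎

**Lemma 2.** *Let $R\ge1$, $T\ge0$ and $x\in M$. There are finitely many points $x_j$ and linear maps $\psi\mapsto\psi_j^\sharp\in\mathcal T_1^{5/4}$, $\psi\mapsto\psi_j^\flat\in\mathcal T_1^{3/2}$ on $\mathcal T_R^{5/4}$ such that, with $w_j=J_{-T}(x_j)$,*
$$\langle L_TF,\psi\rangle_x=\sum_j\langle F,\psi_j^\sharp+\psi_j^\flat\rangle_{x_j},$$
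$$\|\psi_j^\sharp\|_{5/4}\le Ce^{-\mu T/4}w_j\|\psi\|_{5/4},\qquad\|\psi_j^\flat\|_{3/2}\le C\|\psi\|_{5/4}.$$
*The arcs $\varphi_{-T}h_{(-1/2,1/2)}x_j$ are disjoint subarcs of $h_{[-R-2,R+2]}x$ of duration at least $w_j/C$. In particular, $\sum w_j\le C_R$. The constants are independent of $T$ and $x$, and remain valid if $U$ is replaced by $\ell U$ with $0<\ell\le1$.*

*Proof.* For $j\in\mathbb Z$ put $x_j=h_j\varphi_Tx$ and $\kappa_j(s)=\kappa_{-T,\varphi_Tx}(j+s)$. Keep those $j$ for which $\kappa_j([-1,1])$ meets $[-R,R]$. Let $p_j$ be the first-order Taylor polynomial of $\psi$ at $\kappa_j(0)$, and set
$$\psi_j^\flat=\chi_0\cdot p_j\circ\kappa_j,\qquad\psi_j^\sharp=\chi_0\cdot(\psi-p_j)\circ\kappa_j.$$
By (2.1), on $[-1,1]$ we have $\kappa_j'\asymp w_j\le e^{-\mu T}$ and $|\kappa_j''|\le Cw_j$. Taylor's formula gives $\|\psi_j^\sharp\|_{5/4}\le Cw_j^{5/4}\|\psi\|_{5/4}$. The other claims follow from these bounds and (2.2). Replacing $U$ by $\ell U$ preserves $J_t$ and (2.1). ∎

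## 3. The holonomy formula

Let $f\in C^{1+\varepsilon}$ and put $g=d\omega_f(S,U)$. Then $\|g\|_\varepsilon\le C\|f\|_{1+\varepsilon}$ and $\alpha\wedge d\omega_f=g\,\alpha\wedge d\alpha$. The three-form $d\alpha\wedge\omega_f$ vanishes, because $X$ lies in its kernel. Stokes' theorem therefore gives $\int g\,dm=0$.

Fix $R$. For $|s|\le R+1$ and $|\rho|\le\rho_0(R)$, the implicit function theorem gives functions $H,\sigma,q$ such that
$$h_{H(s)}k_\rho x=\varphi_{\sigma(s)}k_{q(s)}h_sx.\tag{3.1}$$
They are $C^{7/4}$ in $(s,\rho)$, uniformly in $x$. At $\rho=0$ we have $(H,\sigma,q)=(s,0,0)$, and at $s=0$ we have $(H,\sigma,q)=(0,0,\rho)$.

**Lemma 3.** *With norms taken in the variable $s$,*
$$\|H-\mathrm{id}\|_{3/2}\le C|\rho|^{1/4},\qquad\|\sigma\|_{7/4}\le C|\rho|,\qquad\sigma'(0)=-\rho+O(|\rho|^{7/4}).\tag{3.2}$$
*For all real $t$,*
$$H'(s)\,L_tf(h_{H(s)}k_\rho x)=L_{t+\sigma(s)}f(h_sx)+G_{t+\sigma(s)}(s),\tag{3.3}$$
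*where*
$$G_t(s)=\int_0^{q(s)}g(\varphi_tk_vh_sx)\,j(s,v)\,dv,$$
*and $j$ is bounded in $C^{3/4}$ with $j(s,0)=1$.*

*Proof.* The function $H'-1$ is $O(|\rho|^{3/4})$ and is bounded in $C^{3/4}$. Interpolation gives the first estimate. Integrating $\partial_\rho q$ gives $\|q\|_{3/4}\le C|\rho|$.

Put $\Sigma(s,v)=k_vh_sx$ and $j=d\alpha(S,\partial_s\Sigma)$. Thus $j$ is the $U$-component of $\partial_s\Sigma$ in the frame $(X,U,S)$. If $\varpi$ is a $C^1$ one-form with $\varpi(S)=0$, Stokes' theorem on rectangles gives
$$\varpi(\partial_s\Sigma)(s,v)=\varpi(U)(h_sx)+\int_0^vd\varpi(S,\partial_s\Sigma)(s,v')\,dv'.\tag{3.4}$$
Differentiating (3.1) gives
$$H'U=\sigma'X+d\varphi_\sigma(\partial_s\Sigma+q'S).$$

Apply $\alpha$ to this identity and use (3.4). We obtain
$$\sigma'(s)=-\int_0^{q(s)}j(s,v)\,dv=-q(s)\int_0^1j(s,vq(s))\,dv,\tag{3.5}$$
which proves the rest of (3.2).

Next apply $\varphi_t^*\omega_f$. Since $[X,S]$ is parallel to $S$, we have $d(\varphi_t^*\omega_f)(S,X)=0$. Also $d(\varphi_t^*\omega_f)(S,U)=g\circ\varphi_t$. Now (3.4), with $\varpi=\varphi_{t+\sigma(s)}^*\omega_f$ for each fixed $s$, gives (3.3). ∎

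For $\operatorname{Re}\lambda>\bar r$ define
$$F_\lambda=F_\lambda f=\int_0^\infty e^{-\lambda t}L_tf\,dt.$$
For every real $t$,
$$F_\lambda=e^{-\lambda t}L_tF_\lambda+\int_0^te^{-\lambda t'}L_{t'}f\,dt'.\tag{3.6}$$
The last term is entire in $\lambda$. For bounded $t$ and $\operatorname{Re}\lambda$, integration by parts shows that it is $O(\|f\|_1/|\lambda|)$ in $C^0$.

**Lemma 4.** *For $\psi\in\mathcal T_R^{5/4}$ and $|\rho|\le\rho_0(R)$,*
$$\langle F_\lambda,\psi\rangle_{k_\rho x}=\langle F_\lambda,e^{\lambda\sigma}\,\psi\circ H\rangle_x+E_\lambda,\tag{3.7}$$
*where $E_\lambda$ extends holomorphically to $\operatorname{Re}\lambda>-\delta_0$. In this half-plane, if $|\lambda\rho|\le K$, then*
$$|E_\lambda|\le C_{R,K}|\rho|\,\|f\|_{1+\varepsilon}\|\psi\|_1.$$

*Proof.* Taking the Laplace transform of (3.3) gives (3.7) with
$$E_\lambda=\int\psi(H(s))e^{\lambda\sigma(s)}\Big[\int_0^\infty e^{-\lambda t}G_t(s)\,dt-\int_0^{\sigma(s)}e^{-\lambda t}\big(L_tf(h_sx)+G_t(s)\big)dt\Big]ds.$$
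The second term is entire and obeys the bound because $\sigma=O(|\rho|)$.

In the first term, integrate in $s$ before $t$. By (3.5) and stable contraction, for $t\ge0$,
$$G_t(s)=-\sigma'(s)\,g(\varphi_th_sx)+O\big(|\rho|e^{-\varepsilon\mu t}\|g\|_\varepsilon\big).$$
Apply Lemma 1 with the test function $\sigma'e^{\lambda\sigma}\psi\circ H$. Its $C^\varepsilon$ norm is at most $C_{R,K}|\rho|\|\psi\|_1$. ∎

## 4. Meromorphic continuation

**Proposition 5.** *The operator $F_\lambda:C^{1+\varepsilon}\to\mathfrak B$ extends meromorphically to $\operatorname{Re}\lambda>-\delta_0$, with polar parts of finite rank. There are $c>\bar r$ and $\tau_n\to\infty$ such that its norm is at most $e^{C\tau_n\log\tau_n}$ on the segments $[-\delta_0/2,c]\pm i\tau_n$.*

*Proof.* We work on the disc
$$\mathbb D_\tau=\{|\lambda-c-i\tau|<c+\delta_0\},\qquad\tau\in\mathbb R,$$
where $c>\bar r$ is chosen below.

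By compactness, there is a finite union of stable arcs such that, for each $x$, some point $\varphi_bh_ax$ with $|a|\le1$ and $0\le b\le1$ lies on it. Choose a net $Z$ in these arcs, with spacing a small fixed multiple of $(|\tau|+2c+1)^{-1}$. Then $\varphi_bh_ax=k_\rho z(x)$ with $z(x)\in Z$, and $|\lambda\rho|\le1$ on $\mathbb D_\tau$.

Combining (2.2), (3.6) and (3.7), for $\psi\in\mathcal T_1^{3/2}$ we get
$$\langle F_\lambda,\psi\rangle_x=\langle F_\lambda,P_x(\lambda)\psi\rangle_{z(x)}+E'_\lambda.$$
Here $P_x(\lambda):\mathcal T_1^{3/2}\to\mathcal T_{R_0-1}^{3/2}$ and $E'_\lambda$ are holomorphic on $\mathbb D_\tau$, with
$$\|P_x(\lambda)\|\le C,\qquad|E'_\lambda|\le C\|f\|_{1+\varepsilon}\|\psi\|_{3/2}.$$
The constants $R_0$ and $C$ are independent of $x$, $c$ and $\tau$.

Let $\mathcal Y$ be the Banach space of bounded families $(Y_x)_{x\in M}$ of linear functionals on $\mathcal T_{R_0}^{5/4}$. It contains $\mathfrak B$ as a closed subspace. With the notation of Lemma 2, define
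$$(\mathcal N(\lambda)Y)_x(\psi)=e^{-\lambda T}\sum_jY_{x_j}(\psi_j^\sharp)+e^{-\lambda T}\sum_jY_{z(x_j)}\big(P_{x_j}(\lambda)\psi_j^\flat\big).$$
By (3.6), on $\mathbb D_\tau\cap\{\operatorname{Re}\lambda>\bar r\}$ we have
$$(I-\mathcal N(\lambda))F_\lambda=\mathcal E(\lambda)f,$$
where $\mathcal E(\lambda):C^{1+\varepsilon}\to\mathcal Y$ is holomorphic on $\mathbb D_\tau$ and bounded uniformly in $\tau$.

We now make three choices.

* Since $\delta_0<\mu/8$, the first term of $\mathcal N$ has norm at most $Ce^{-\mu T/8}$. Fix $T>0$ so that this is at most $1/8$.
* We have $\|\mathcal N(\lambda)\|\le C_Te^{-T\operatorname{Re}\lambda}$. Fix $c$ so that $\|\mathcal N(c+i\tau)\|\le1/8$.
* The inclusion $\mathcal T^{3/2}_{R_0-1}\to\mathcal T^{5/4}_{R_0}$ is a norm limit of finite-rank maps $\Lambda$, for example cut-off Fourier sums. Let $\mathcal K(\lambda)$ be the second term of $\mathcal N$ with $P$ replaced by $\Lambda P$. Fix $\Lambda$ so that $\|\mathcal N-\mathcal K\|\le1/4$ on $\mathbb D_\tau$.

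The operator $\mathcal K$ factors through a fixed space of dimension at most $N$, where $N\asymp2+|\tau|$. Put
$$\mathcal K'=(I-\mathcal N+\mathcal K)^{-1}\mathcal K,\qquad\Delta(\lambda)=\det(I-\mathcal K'(\lambda)).$$
Then $I-\mathcal N=(I-\mathcal N+\mathcal K)(I-\mathcal K')$. Moreover $\|\mathcal K'\|\le C$ on the disc and $\|\mathcal K'\|\le1/2$ at its centre. Hence, using Cayley–Hamilton for the inverse,
$$|\Delta(c+i\tau)|\ge2^{-N},\qquad|\Delta|\le C^N,\qquad\|\Delta\cdot(I-\mathcal N)^{-1}\|\le C^N.$$
This continues $F_\lambda$ meromorphically to $\mathbb D_\tau$. The continuations agree on overlaps. They take values in $\mathfrak B$, because their images in $\mathcal Y/\mathfrak B$ vanish on an open set.

By Jensen's formula, $\Delta$ has $O(N)$ zeros in the concentric disc of radius $c+7\delta_0/8$. Divide by their Blaschke product and apply Harnack's inequality. This gives $|\Delta|\ge e^{-CN\log N}$ at all points of the disc of radius $c+3\delta_0/4$ whose distance from the zeros is at least $N^{-2}$. The excluded discs have total diameter $O(1/N)$. So, for large $\tau$, a segment $[-\delta_0/2,c]+i\tau'$ with $\tau'=\tau+O(1/\tau)$ avoids them. Complex conjugation gives the same bound at height $-\tau'$. ∎

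The identities (3.6) and (3.7) now hold throughout $\operatorname{Re}\lambda>-\delta_0$. Put $\Pi_\lambda=\operatorname{Res}_{z=\lambda}F_z$. By (3.6),
$$L_t\Pi_\lambda f=\Pi_\lambda L_tf=\operatorname{Res}_{z=\lambda}e^{zt}F_zf.\tag{4.1}$$
Thus $L_t=e^{tA_\lambda}$ on $\operatorname{Ran}\Pi_\lambda$, with $A_\lambda-\lambda$ nilpotent, and the polar coefficients of $F_z$ are $(A_\lambda-\lambda)^j\Pi_\lambda$. In particular, $F_zf$ is regular at $\lambda$ if and only if $\Pi_\lambda f=0$.

Since $\varepsilon\in(0,\frac14]$ is arbitrary, $\Pi_\lambda$ is continuous on $C^{1+}$ when $\operatorname{Re}\lambda\ge0$.

**Lemma 6.** *The poles of $F_\lambda$ in $\operatorname{Re}\lambda\ge0$ are the points of $\mathcal R$, with the same orders. The elements of $\mathcal C_\lambda$ extend to $C^{1+}$, and*
$$\mathcal I_\lambda=\{l\circ\Pi_\lambda:l\in(\operatorname{Ran}\Pi_\lambda)^*\},\qquad\dim\mathcal I_\lambda=\dim\mathcal C_\lambda.$$

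*Proof.* Taking the divergence of $\varphi_t^*U=U/J_t$ and letting $t\to-\infty$ gives
$$\operatorname{div}U=-\int_0^\infty L_{-t}(Ur)\,dt.$$
By (2.1), this function is uniformly $C^{3/4}$ along unstable leaves. In a flow box $(z,s)\mapsto h_sz$ we have $dm=\varrho_z(s)\,ds\,dz$ with $\partial_s\log\varrho_z=\operatorname{div}U$. So $\varrho_z$ is bounded in $C^{7/4}$. Consequently $\int aF\,dm$ extends to $F\in\mathfrak B$, with bound $C\|a\|_{5/4}\|F\|$.

Suppose this pairing vanishes for all $a\in C^{7/4}$. Taking $a=b(z)\psi(s)$ and using continuity in $z$ gives $\langle F,\varrho_z\psi\rangle_z=0$ for all $z$ and all $\psi\in C^{7/4}$ of small support. Hence $F=0$.

Let $\omega$ be smooth with $\omega(X)=0$, and let $Y=aU+bS+b'X$ be a smooth vector field. Then
$$\int(\mathbf R(\lambda)\omega)(Y)\,dm=\int a\,F_\lambda(\omega(U))\,dm+\int_0^\infty e^{-\lambda t}\!\int b\,J_t^{-1}\,\omega(S)\circ\varphi_t\,dm\,dt.$$
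The last term is holomorphic in $\operatorname{Re}\lambda>-\mu$. The coefficients $a$ that occur approximate every $C^{7/4}$ function in the $C^{5/4}$ norm. So a polar coefficient of $\mathbf R(\lambda)\omega$ vanishes exactly when the corresponding coefficient of $F_\lambda(\omega(U))$ does.

Finally, the functions $\omega(U)$ approximate every $C^{1+\varepsilon}$ function in the $C^{1+\varepsilon/2}$ norm. Since the polar coefficients have finite rank, all the claims follow. ∎

## 5. The high-frequency estimate

**Proposition 7.** *Let $2\le p<\infty$ and $0\le\eta<\mu/p$. There are $C,\tau_0$ such that, if $-\delta_0<\operatorname{Re}\lambda\le\eta$ and $\tau=\operatorname{Im}\lambda$ satisfies $|\tau|\ge\tau_0$, then $\lambda$ is not a pole and*
$$\|F_\lambda f\|\le C|\tau|^{-1+1/p}\|f\|_{1+\varepsilon}.$$

We will show that widening a test function by a factor $L$ multiplies the $L^p$ size of its pairing with $F_\lambda$ by at most about $L^{\eta/\mu}$, and by at least about $L^{1/p}$. Both bounds hold up to errors $O(1/|\tau|)$, so that size must itself be $O(1/|\tau|)$.

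*Proof.* Poles are isolated, so it suffices to prove the bound away from them. Normalize $\|f\|_{1+\varepsilon}=1$ and write $F=F_\lambda f$. For $0<\ell\le1$ and $a\in\{\frac54,\frac32\}$ put
$$[\psi]_\ell(x)=\langle F,\psi(\cdot/\ell)\rangle_x,\qquad n_\ell(\psi)=\|[\psi]_\ell\|_{L^p(m)},$$
$$Q^a_{\ell,R}(x)=\sup\{|[\psi]_\ell(x)|:\psi\in\mathcal T_R^a,\ \|\psi\|_a\le1\},\qquad N_\ell^a=\|Q^a_{\ell,1}\|_{L^p(m)}.$$
We omit the superscript when $a=\frac54$. The functions $Q^a_{\ell,R}$ are bounded and lower semicontinuous. Since $h_s$ has bounded Jacobian for bounded $s$, we have $\|Q^a_{\ell,R}\|_{L^p}\le C_RN^a_\ell$.

Below, $C$ is independent of $\ell$, $L$, $\Xi$ and $\lambda$. The constants in $O(|\tau|^{-1})$ may depend on $\ell$, $L$ and $\Xi$, but not on $\lambda$ or $f$.

**Step 1: smoother test functions suffice.** Apply (3.6) and Lemma 2 for $\ell U$. Since $w_j\ge e^{-\bar rT}$,
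$$Q_{\ell,1}(x)\le Ce^{-\mu T/8}\sum_jw_jQ_{\ell,1}(x_j)+C_T\sum_jw_jQ^{3/2}_{\ell,1}(x_j)+O(|\tau|^{-1}).$$
For $|s|\le1$ we have $Q^a_{\ell,1}(x_j)\le Q^a_{\ell,2}(h_{\ell s}x_j)$. The disjointness in Lemma 2 then gives
$$\sum_jw_jQ^a_{\ell,1}(x_j)\le C\int_{-3}^3Q^a_{\ell,2}(\varphi_Th_{\ell s}x)\,ds.$$
Because $\varphi_T$ preserves $m$, the right side has $L^p$ norm at most $CN^a_\ell$, uniformly in $T$. Fixing $T$ large, we obtain
$$N_\ell\le CN_\ell^{3/2}+O(|\tau|^{-1}).\tag{5.1}$$

**Step 2: change of scale.** Let $1\le L\le1/\ell$. Define $t=t(x)$ by $J_t(x)=L$, so that $0\le t\le\mu^{-1}\log L$. The map $x\mapsto y=\varphi_{t(x)}x$ is the time-$\log L$ map of the flow of $X/r$. It therefore preserves $r\,dm$, which is comparable to $m$.

By (2.2) and (3.6),
$$[\psi]_{L\ell}(y)=e^{\lambda t}[\tilde\psi]_\ell(x)+O(|\tau|^{-1}\|\psi\|_0),\qquad\tilde\psi(s)=\psi\Big(\frac{\kappa_{t,x}(\ell s)}{L\ell}\Big).$$
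The change of variable has inverse $s\mapsto\kappa_{-t,y}(L\ell s)/\ell$. This inverse has derivative $1$ at $0$, and has bounded distortion on $[-1,1]$ by (2.1). So $\psi\mapsto\tilde\psi$ maps $\mathcal T_1^{5/4}$ into $\mathcal T_C^{5/4}$ with norm at most $C$. Hence
$$N_{L\ell}\le CL^{\eta/\mu}N_\ell+O(|\tau|^{-1}).\tag{5.2}$$

**Step 3: modulation.** Write $e_\xi(s)=e^{i\xi s}$. Fix $\psi\in C_c^\infty(\mathbb R)$, $\Xi\ge1$ and $\epsilon'>0$. We claim that, if $\ell$ is small enough and then $|\tau|$ is large enough,
$$n_\ell(e_\xi\psi)\le2n_\ell(\psi)+\epsilon'N_\ell+O(|\tau|^{-1})\qquad\text{for }|\xi|\le\Xi.\tag{5.3}$$

Take $\rho=-\xi/(\tau\ell)$, so that $|\lambda\rho|\le2\Xi/\ell$. Lemma 4 gives
$$[\psi]_\ell(k_\rho x)=[\psi^*]_\ell(x)+O(|\tau|^{-1}),\qquad\psi^*(s)=e^{\lambda\sigma(\ell s)}\psi\big(H(\ell s)/\ell\big).$$
Let $\psi$ be supported in $[-R,R]$ and assume $(R+1)\ell\le1$. By (3.2), the following hold on $[-R-1,R+1]$, uniformly in $x$ and $\xi$:

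* $\lambda\sigma(\ell s)-\lambda\ell\sigma'(0)s$ has $C^{7/4}$ norm at most $C_R\Xi\ell^{3/4}$;
* for fixed $\ell$, as $|\tau|\to\infty$, we have $\lambda\ell\sigma'(0)\to i\xi$, and $H(\ell s)/\ell\to s$ in $C^{3/2}$.

Thus $\|\psi^*-e_\xi\psi\|_{5/4}$ can be made as small as we wish. The Jacobian of $k_\rho$ tends to $1$ as $|\tau|\to\infty$. Taking $L^p$ norms proves (5.3).

**Step 4: one test function suffices.** Fix $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Let $\psi\in\mathcal T_1^{3/2}$ have norm at most $1$. Then $|\hat\psi(\xi)|\le C(1+|\xi|)^{-3/2}$. The function $\psi_\Xi$ with Fourier transform $\chi(2\xi/\Xi)\hat\psi(\xi)$ satisfies $\|\psi-\psi_\Xi\|_{5/4}\le C\Xi^{-1/4}$.

Write $\psi=\chi\psi_\Xi+\chi(\psi-\psi_\Xi)$ and apply Fourier inversion to $\psi_\Xi$. This gives
$$Q^{3/2}_{\ell,1}\le C\int_{|\xi|\le\Xi}(1+|\xi|)^{-3/2}\,|[e_\xi\chi]_\ell|\,d\xi+C\Xi^{-1/4}Q_{\ell,2}.$$
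Take $L^p$ norms and use (5.1) and (5.3), with $\Xi$ a large constant and $\epsilon'$ a small one. For small $\ell$ and then large $|\tau|$, we get
$$N_\ell\le Cn_\ell(\chi)+O(|\tau|^{-1}).\tag{5.4}$$

**Step 5: Hausdorff–Young.** Let $4\le L\le1/\ell$ and put $\chi_L=\chi(\cdot/L)$. For every real $b$,
$$[\chi_L\,\chi(\cdot-b)]_\ell(x)=\frac1{2\pi}\int e^{-i\xi b}\,\hat\chi(\xi)\,[e_\xi\chi_L]_\ell(x)\,d\xi.$$
For $|b|\le L/2$, the left side equals $[\chi]_\ell(h_{\ell b}x)$, whose $L^p(m)$ norm is at least $n_\ell(\chi)/C$.

Apply the Hausdorff–Young inequality in $b$ for each $x$. Then take the $L^p$ norm in $x$ and use Minkowski's integral inequality, which applies because $p'=p/(p-1)\le p$. We obtain
$$L^{1/p}n_\ell(\chi)\le C\,\big\|\hat\chi(\xi)\,n_\ell(e_\xi\chi_L)\big\|_{L^{p'}(d\xi)}.$$

We have $n_\ell(e_\xi\chi_L)\le C_L(1+|\xi|)^2N_\ell$, and $\hat\chi$ decays rapidly. Choose $\Xi=\Xi(L)$ so that the region $|\xi|>\Xi$ contributes at most $N_\ell$ to the last norm. For $|\xi|\le\Xi$, use (5.3) with $\epsilon'=1$, then $n_\ell(\chi_L)=n_{L\ell}(\chi)\le CN_{L\ell}$, and then (5.2). Together with (5.4), this gives
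$$L^{1/p}N_\ell\le CL^{\eta/\mu}N_\ell+O(|\tau|^{-1}).$$

Since $\eta/\mu<1/p$, we can fix $L$ so that $L^{1/p}\ge2CL^{\eta/\mu}$. Next fix $\Xi(L)$, then $\ell$, then $\tau_0$. We conclude that $N_\ell=O(|\tau|^{-1})$. As $\ell$ is now fixed, also $N_1=O(|\tau|^{-1})$.

**Step 6: the supremum.** Fix $x_0\in M$. The points $x=\varphi_bh_sk_\rho x_0$ with $0\le b,s\le1$ and $|\rho|\le1/|\tau|$ fill a set of measure at least $1/(C|\tau|)$. For each of them, (3.7), (2.2) and (3.6) give
$$Q_{1,1}(x_0)\le CQ_{1,R}(x)+O(|\tau|^{-1})$$
with a fixed $R$. Averaging in $L^p$ over this set yields
$$\|F\|\le C|\tau|^{1/p}N_1+O(|\tau|^{-1})=O(|\tau|^{-1+1/p}).\qquad∎$$

Take $p=2$. The set $\mathcal R$ does not depend on the choice of $\mu<\mu_{\min}$, so Proposition 7 and Lemma 6 prove the finiteness assertion of Theorem C.

## 6. The explicit formula

### Contour shifting

Fix
$$0<\delta<\min\big(\delta_0(\varepsilon)/2,\ \delta_0(\varepsilon/2),\ \varepsilon\mu/4\big)$$
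so small that there is no pole with $0<|\operatorname{Re}\lambda|\le\delta$. This is possible by Proposition 7. Put $\tilde F_\lambda=F_\lambda f-f/(\lambda+1)$.

**Lemma 8.** *If $|\operatorname{Re}\lambda|\le\delta$ or $\operatorname{Re}\lambda=c$, and $|\tau|$ is large, then*
$$\|\tilde F_\lambda\|\le C|\tau|^{-1-\varepsilon/4}\|f\|_{1+\varepsilon}.$$

*Proof.* Let $t_0=\pi/|\tau|$ and $f'=L_{t_0}f-f$. Interpolation gives $\|f'\|_{1+\varepsilon/2}\le C|\tau|^{-\varepsilon/2}\|f\|_{1+\varepsilon}$. By (3.6),
$$F_\lambda f'=(e^{\lambda t_0}-1)(F_\lambda f-f/\lambda)+O(t_0^2\|f\|_1),$$
and $|e^{\lambda t_0}-1|\ge1$. In the strip, bound $F_\lambda f'$ by Proposition 7 with exponent $\varepsilon/2$ and $p=4/\varepsilon$. On $\operatorname{Re}\lambda=c$, use $\|F_\lambda f'\|\le C\|f'\|_1/|\lambda|$, which follows by integration by parts. ∎

Let $\mathfrak B_+$ be the Banach space of $F\in\mathfrak B$ with
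$$\|F\|_+=\sup_{t\le0}e^{-\delta t}\|L_tF\|<\infty.$$
It contains $C^0(M)$. By (4.1), it also contains $\operatorname{Ran}\Pi_\lambda$ when $\operatorname{Re}\lambda>0$.

**Proposition 9.** *The limit*
$$\beta_f=\lim_{\theta\downarrow0}\lim_{n\to\infty}\sum_{\operatorname{Re}\lambda>0,\ |\operatorname{Im}\lambda|<\tau_n}e^{\theta A_\lambda^2}\Pi_\lambda f$$
*exists in $\mathfrak B_+$, and $\|\beta_f\|_+\le C\|f\|_{1+\varepsilon}$. For $t\ge0$,*
$$\Big\|L_t(f-\beta_f)-\sum_{\operatorname{Re}\lambda=0}L_t\Pi_\lambda f\Big\|\le Ce^{-\delta t}\|f\|_{1+\varepsilon}.\tag{6.1}$$

*Proof.* For $\eta\in\{-\delta,\delta,c\}$, $0\le\theta\le1$ and $t\in\mathbb R$ put
$$\Gamma^\theta_\eta(t)=\frac1{2\pi i}\int_{\operatorname{Re}z=\eta}e^{\theta z^2+zt}\tilde F_z\,dz.$$
By Lemma 8, $e^{-\eta t}\Gamma_\eta^\theta(t)$ is bounded in $\mathfrak B$ by $C\|f\|_{1+\varepsilon}$. As $\theta\downarrow0$, it converges to $e^{-\eta t}\Gamma_\eta^0(t)$ uniformly in $t$. Laplace inversion gives $\Gamma_c^0(t)=L_tf-e^{-t}f$ for $t\ge0$.

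For $\theta>0$, apply the residue theorem on the rectangle $[\delta,c]+i[-\tau_n,\tau_n]$. On the horizontal sides, the factor $e^{-\theta\tau_n^2}$ dominates the bound $e^{C\tau_n\log\tau_n}$ of Proposition 5. So, by (4.1),
$$\Gamma_c^\theta(t)-\Gamma_\delta^\theta(t)=\lim_{n\to\infty}L_t\sum_{\operatorname{Re}\lambda>0,\ |\operatorname{Im}\lambda|<\tau_n}e^{\theta A_\lambda^2}\Pi_\lambda f.$$
For $t\le0$ we have $|e^{zt}|\le e^{\delta t}$ on all these contours. Hence both limits defining $\beta_f$ exist in $\mathfrak B_+$, with the stated bound, and $L_t\beta_f=\Gamma^0_c(t)-\Gamma_\delta^0(t)$ for all $t$.

For $t\ge0$ it follows that $L_t(f-\beta_f)=e^{-t}f+\Gamma^0_\delta(t)$. By Lemma 8 we may shift this last contour to $\operatorname{Re}z=-\delta$, which gives (6.1). ∎

### From leafwise distributions to cocycles

**Lemma 10.** *Each $F\in\mathfrak B_+$ defines a cocycle $F(\gamma)$, linearly in $F$. It equals $\int_\gamma F$ for continuous $F$, and $F(\varphi_t\gamma)=(L_tF)(\gamma)$. For every integer $n$,*
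$$|F(\gamma)|\le C|\varphi_{-n}\gamma|\,\|L_nF\|+C\sum_{j<n}\|L_jF\|.\tag{6.2}$$
*If $\|L_tF\|\le Be^{-\delta|t|}$ for all $t$, then there is a continuous $u$ with $F(\gamma)=u(y)-u(x)$ for every arc from $x$ to $y$. If in addition $F\in C^1(M)$, then $\|u\|_{\varepsilon_1}\le C(B+\|F\|_1)$ for some $\varepsilon_1>0$ independent of $F$.*

*Proof.* By (2.2), $F$ pairs with compactly supported $C^{5/4}$ functions on a leaf, independently of the base point. Fix a smooth $\Theta$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. For real $n$, define a function on the leaf through $x$ by
$$\Theta_{n,x}(h_sx)=\Theta(\kappa_{-n,x}(s)).$$
For an arc $\gamma$ from $x$ to $y$ put
$$I_n(\gamma)=\langle F,\Theta_{n,x}-\Theta_{n,y}\rangle,\qquad W_n(x)=\langle F,\Theta_{n,x}-\Theta_{n+1,x}\rangle.$$
Then $I_n$ is a cocycle, $W_n$ is continuous, and
$$I_n(\gamma)-I_{n+1}(\gamma)=W_n(x)-W_n(y).$$
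With $z=\varphi_{-n}x$, (2.2) gives
$$W_n(x)=\langle L_nF,\Theta-\Theta\circ\kappa_{-1,z}\rangle_z,\qquad I_n(\gamma)=\int_0^{|\varphi_{-n}\gamma|}\langle L_nF,\Theta'\rangle_{h_sz}\,ds.\tag{6.3}$$
Thus $|W_n|\le C\|L_nF\|$ and $|I_n(\gamma)|\le C|\varphi_{-n}\gamma|\,\|L_nF\|$. The first bound also holds with $n+1$ replaced by any number in $[n,n+1]$.

Therefore $F(\gamma)=\lim_{n\to-\infty}I_n(\gamma)$ exists along real $n$, uniformly in $\gamma$, and for integer $n$,
$$F(\gamma)=I_n(\gamma)+\sum_{j<n}\big(W_j(x)-W_j(y)\big).$$
This proves (6.2). Equivariance follows from $\Theta_{n+t,\varphi_tx}\circ\varphi_t=\Theta_{n,x}$. For continuous $F$, the limit is $\int_\gamma F$ by dominated convergence.

If $\|L_tF\|\le Be^{-\delta|t|}$, let $n\to+\infty$ and take $u=-\sum_{j\in\mathbb Z}W_j$. If also $F\in C^1$, then (6.3) shows that $W_j$ has Lipschitz constant at most $Ce^{C'|j|}\|F\|_1$. Interpolating with $|W_j|\le CBe^{-\delta|j|}$, the series converges in $C^{\varepsilon_1}$ for $\varepsilon_1<\delta/(C'+\delta)$. ∎

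### Proof of Theorem B

By (F3), for $t\ge0$,
$$|\gamma|\le2\ \Rightarrow\ |\varphi_t\gamma|\le Ce^{h_{\rm top}t},\qquad\quad|\gamma|\le e^{h_{\rm top}t}\ \Rightarrow\ |\varphi_{-t}\gamma|\le C.\tag{6.4}$$
By Lemma 6, we can write $\Pi_\lambda f=\sum_jD_{\lambda,j}(f)\beta_{\lambda,j}$ with $\beta_{\lambda,j}\in\operatorname{Ran}\Pi_\lambda$. Lemma 10 turns $\operatorname{Ran}\Pi_\lambda$ into the required space of cocycles. Their growth bound follows from (4.1), (6.4), and (6.2) with $n=\lceil\log|\gamma|/h_{\rm top}\rceil$.

**(a)** By (6.2) with $n=0$, convergence in $\mathfrak B_+$ implies uniform convergence on arcs of bounded duration. So Proposition 9 gives the existence of the limit. For the remainder, apply (6.2) to $F=f-\beta_f$ with $n=\lceil\mu^{-1}\log(2+|\gamma|)\rceil$. Then $|\varphi_{-n}\gamma|\le1$, and Proposition 9 gives $\sum_{j\le n}\|L_jF\|\le Cn^k\|f\|_{1+\varepsilon}$.

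**(b)** In this case $\|L_t(f-\beta_f)\|\le Ce^{-\delta|t|}\|f\|_{1+\varepsilon}$, and Lemma 10 applies.

**(c)** For $\psi\in\mathcal T_1^{5/4}$,
$$\langle L_tf,\psi\rangle_x=-\int\psi'(s)\Big(\int_{\varphi_th_{[-1,s]}x}f\Big)ds.$$
If the limsup were zero, (6.4) would give $\|L_tf\|=o(e^{t\operatorname{Re}\lambda})$. Then $bF_{\lambda+b}f\to0$ as $b\downarrow0$, so $F_zf$ would be regular at $\lambda$. This contradicts $\Pi_\lambda f\ne0$. ∎

## 7. Proof of Theorem A

The extension and dimension statements are Lemma 6. Condition (1) says that $\Pi_\lambda f=0$ for all $\lambda\in\mathcal R$.

**(1) ⇒ (4).** We have $\beta_f=0$, so (6.1) gives
$$\|L_tf\|\le Ce^{-\delta|t|}\|f\|_{1+\varepsilon}.\tag{7.1}$$
Apply Lemma 10 to $F=f$.

**(4) ⇒ (3)** is immediate.

**(3) ⇒ (1).** For $\psi\in\mathcal T_1^{5/4}$ and almost every $x$,
$$\langle L_tf,\psi\rangle_x=-\int\psi'(s)\,u(\varphi_th_sx)\,ds.$$
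As an operator applied to $u$, the right side is bounded on $L^1(m)$ uniformly in $t$. For smooth $u$ it tends to zero as $t\to\infty$, by Lemma 1 and $\int\psi'=0$. By density it tends to zero for every $u\in L^1(m)$.

Hence the $L^1(m)$-valued function $\lambda\mapsto\langle F_\lambda f,\psi\rangle$ is holomorphic in $\operatorname{Re}\lambda>0$ and is $o(1/\operatorname{Re}\lambda)$ as $\operatorname{Re}\lambda\downarrow0$. It therefore has no pole in $\operatorname{Re}\lambda\ge0$. Since $\psi$ is arbitrary and the pairings are continuous in $x$, (1) follows.

Applied to $f=Uw$, this shows that $\mathcal I_\lambda$ consists of invariant distributions. Thus **(2) ⇒ (1)**.

**(1) ⇒ (2).** Let $D$ be an invariant distribution. Replace $f$ by $\int\phi(t)L_tf\,dt$, where $\phi\in C_c^\infty(\mathbb R)$ runs through an approximate identity. These functions converge to $f$ in $C^{1+\varepsilon/2}$. So we may assume that $f_1=(X+r)f$ lies in $C^{1+\varepsilon}$ and, by (7.1), that $\|L_tf\|+\|L_tf_1\|=O(e^{-\delta t})$ as $t\to\infty$.

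Put $b_t(x)=\langle L_tf,\chi_0\rangle_x$. We claim that
$$\|b_t\|_1=O(e^{-\delta t}).\tag{7.2}$$
The bound is immediate for $b_t$ and for $Ub_t=-\langle L_tf,\chi_0'\rangle$. Differentiating (2.2) gives
$$Xb_t(x)=\langle L_tf_1,\chi_0\rangle_x+\Big\langle L_tf,\ \chi_0'(s)\int_0^sr(h_{s'}x)\,ds'\Big\rangle_x=O(e^{-\delta t}).$$
Integrate (3.3) against $\chi_0\circ H$ and differentiate at $\rho=0$. With a dot denoting this derivative,
$$Sb_t(x)=\langle L_tf,\chi_0'\dot H\rangle_x+\langle L_tf_1,\chi_0\dot\sigma\rangle_x+\langle g\circ\varphi_t,\chi_0\dot q\rangle_x.$$
By (3.1), $dh_s(S(x))=\dot\sigma X+\dot qS-\dot HU$. The left side solves the variational equation of $U$, whose coefficients are $C^{3/4}$. So $\dot H$, $\dot\sigma$ and $\dot q$ are uniformly $C^{7/4}$ in $s$, and the first two terms are $O(e^{-\delta t})$. The third is $O(e^{-\delta t})$ by Lemma 1. This proves (7.2).

Next, $L_tf-b_t=Uw_t$ with
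$$w_t=-\int\chi_0(s)\int_0^s(L_tf)\circ h_{s'}\,ds'\,ds\in C^{1+\varepsilon}.$$
Hence $f-L_{-t}b_t=U(w_t\circ\varphi_{-t})$, and so $D(f)=D(L_{-t}b_t)$.

For $t\ge0$ we have $|d\varphi_{-t}|\le C/J_{-t}$ pointwise, and therefore
$$|dJ_{-t}|\le C\int_0^t\frac{J_{-t}}{J_{-s}}\,ds\le C.$$
Thus $L_{-t}$ is uniformly bounded on $C^1$, and $\|L_{-t}b_t\|_1=O(e^{-\delta t})$. Also $\|L_{-t}b_t\|_{1+\varepsilon}=O(e^{Ct})$. By interpolation, $L_{-t}b_t\to0$ in $C^{1+\varepsilon'}$ for some $\varepsilon'>0$. Hence $D(f)=0$.

**Density.** Let $D$ be invariant and let $E\subset C^{1+}$ be finite-dimensional. By (1) ⇒ (2), $D|_E$ vanishes on the common kernel of the spaces $\mathcal I_\lambda|_E$. So it lies in their span, which is the asserted weak-∗ density. ∎

## 8. Infinitely many obstructions

It remains to show that $\mathcal R$ is infinite. The proof uses that Theorem A holds for arbitrarily small $\varepsilon$.

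By (F3), the product of $ds$ with the weak stable measure defines, after normalization, an $h_s$-invariant probability measure $\nu$. A stable arc of length $\rho<1$ still has bounded length after flowing backward for time $\bar r^{-1}\log(1/\rho)$. So it has mass $O(\rho^d)$, where $d=h_{\rm top}/\bar r>0$.

Balls of radius $\rho$ therefore have $\nu$-measure $O(\rho^{2+d})$. Consequently, the $\rho$-neighbourhood of an orbit arc of duration $T\ge1$ has $\nu$-measure at most $CT\rho^{1+d}$.

Suppose that $\sum_\lambda\dim\mathcal I_\lambda=n<\infty$, and take $\varepsilon<\min(d,\frac14)$. Choose $x_0,\dots,x_n$ independently with law $\nu$, and put $\gamma_i=h_{[0,T]}x_i$. By invariance of $\nu$, the expected total time that these arcs spend within distance $\rho$ of one of the others is at most
$$C(n+1)^2T^2\rho^{1+d}.$$
Take $T=c_n\rho^{-1-d}$, with $c_n>0$ so small that this is at most $T/2$. Fix points $x_i$ for which that total time is at most $T/2$.

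For each $i$, choose a smooth $0\le f_i\le1$ that vanishes on $\bigcup_{j\ne i}\gamma_j$, equals $1$ outside the $\rho$-neighbourhood of this union, and satisfies $\|f_i\|_{1+\varepsilon}\le C\rho^{-1-\varepsilon}$. Then $\int_{\gamma_i}f_i\ge T/2$.

There are $n+1$ functions and only $n$ obstructions. So some combination $f=\sum a_if_i$ with $\max|a_i|=1$ satisfies condition (1) of Theorem A. Choose $i$ with $|a_i|=1$. Condition (4) gives
$$\frac{c_n}2\rho^{-1-d}=\frac T2\le\Big|\int_{\gamma_i}f\Big|\le2C_1\|f\|_{1+\varepsilon}\le C(n+1)\rho^{-1-\varepsilon}.$$
This fails as $\rho\to0$. Each $\mathcal I_\lambda$ is finite-dimensional, so $\mathcal R$ is infinite. Theorem C is proved. ∎

*Proof of Corollary D.* Put $\Psi(T)=\sum_{jT_{\mathfrak p}\le T}T_{\mathfrak p}$. For large $\operatorname{Re}\lambda$,
$$\frac{\zeta'(\lambda)}{\zeta(\lambda)}=\lambda\int_0^\infty e^{-\lambda T}\Psi(T)\,dT.$$
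An error term $O(e^{\eta T})$ with $0<\eta<\mu_{\min}/2$ would leave $h_{\rm top}$ as the only zero of $\zeta$ in $\operatorname{Re}\lambda>\eta$. By Theorem C there are infinitely many. ∎
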